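\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem*{claim}{Claim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\e{\epsilon}
\def\M{{\bf M}}
\def\pa{\partial}
\def\E{{\bf E}}
\def\G{\mathsf{G}}
\def\R{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\par\smallskip}

\begin{document}

\title[Li-Yau bound and limit spaces under an $L^2$ curvature condition]
{Li-Yau gradient bound and the structure of collapsing manifolds under an $L^2$ Ricci curvature condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every closed Riemannian manifold the optimal Li-Yau inequality holds in the mean, with an error controlled by an $L^2$ norm of the negative part of the Ricci curvature. The exponent does not depend on the dimension, the norm need not be small, and the manifold may collapse. We then prove that $n$-manifolds with a bound on such a norm form a precompact family of metric measure spaces, for a distance defined by the heat kernel, and that every limit is rectifiable and has a single integer dimension. Thus the theorems of Gromov, Cheeger-Colding and Colding-Naber have counterparts in a setting where volume doubling, the Poincar\'e inequality and Gaussian bounds can all fail. The result applies to K\"ahler metrics of bounded Calabi energy in every dimension.
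\end{abstract}
\maketitle

\section{Introduction}

On a complete Riemannian manifold $(\M^n,g)$ with $Ric\ge 0$, every positive solution of the heat equation
\be\label{HE}
\pa_t u=\Delta u
\ee
obeys the inequality of Li and Yau \cite{LY},
\be\label{LY}
\frac{|\nabla u|^2}{u^2}-\frac{\pa_t u}{u}\le \frac{n}{2t}.
\ee
Versions with an error term hold when $Ric\ge -K$. Gradient bounds of this kind, together with volume comparison, underlie the structure theory of manifolds with Ricci curvature bounded below. Three basic theorems of that theory allow collapsing. The manifolds form a precompact family (Gromov \cite{Gr}), the limits are rectifiable (Cheeger-Colding \cite{CC}), and each limit has the same dimension almost everywhere (Colding-Naber \cite{CN}). See \cite{MN} and \cite{BS} for the extension to $RCD$ spaces.

In many problems only integrals of the curvature are under control. Let $|Ric^-|$ be the negative part of the lowest eigenvalue of the Ricci tensor. Zhang and Zhu \cite{ZZ1} proved a Li-Yau bound on noncollapsed manifolds with $|Ric^-|\in L^p$, $p>n/2$. In \cite{ZZ2}, using \cite{PeWe} and \cite{DWZ}, they treated collapsing manifolds for which the averaged $L^p$ norm on unit balls is small. Rose \cite{Ro} and Carron \cite{Ca} replaced this assumption by the smallness of a Kato constant. Under a Kato condition, Carron, Mondello and Tewodrose \cite{CMT1}, \cite{CMT2} recovered the structure theorems above. Recent developments include \cite{BRRT} and \cite{FLZ}.

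These works treat $Ric^-$ as a perturbation that is small around every point. Their conclusions require this, since volume doubling is lost if the smallness is dropped or if $p<n/2$ (see \cite{Ya}, \cite{Au}). However, the norm that geometry supplies is often the $L^2$ norm, whatever the dimension, and it is seldom small. K\"ahler metrics with bounded scalar curvature are a typical example. In this paper we show that an $L^2$ bound alone gives a Li-Yau inequality and a version of each of the three structure theorems.

All manifolds below are closed and connected. We begin with the gradient bound.

\begin{theorem}\label{thm LY}
Let $u$ be a positive solution of \eqref{HE} on $\M^n\times(0,\infty)$ with $\int_\M u\,dx=1$, and put
\[
K(t)=\left(\frac{1}{t^3}\int_0^t s^2\int_\M |Ric^-|^2\,u(x,s)\,dx\,ds\right)^{1/2}.
\]
Then for all $t>0$,
\be\label{mean LY}
\int_\M\left(\frac{|\nabla u|^2}{u^2}-\frac{\pa_t u}{u}-\frac{n}{2t}\right)_+u\,dx\le 4(n+8)\left(K(t)+tK(t)^2\right).
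\ee
\end{theorem}

When $Ric\ge0$ this is exactly \eqref{LY}. To state the structure theorem, let $p_t(x,z)$ be the heat kernel. To a base point $O\in\M$ we attach the probability measure
\[
d\nu_O(z)=\left(\int_0^\infty e^{-\tau}p_\tau(O,z)\,d\tau\right)dz,
\]
which plays the role of the normalized volume of the unit ball at $O$. Under an $L^2$ curvature bound the Riemannian distance can be destroyed by thin shortcuts that heat does not see (Remark \ref{rmk}). We therefore use the diffusion distance
\be\label{delta}
\delta(x,y)^2=\int_0^1t^2\int_\M\left(\sqrt{p_t(x,z)}-\sqrt{p_t(y,z)}\right)^2dz\,dt .
\ee
The inner integral is nonincreasing in $t$. Hence every solution of \eqref{HE} with $|u|\le1$ satisfies $|u(x,t)-u(y,t)|\le 2\sqrt3\,t^{-3/2}\delta(x,y)$ for $0<t\le1$, so points that are close for $\delta$ are not distinguished by the heat flow.

A measure is called {\it $k$-rectifiable} if it is absolutely continuous with respect to the Hausdorff measure $\mathcal H^k$ and is concentrated on countably many Borel sets, each bi-Lipschitz to a subset of $\R^k$. For $k=0$ this means that it is purely atomic. The main result is the following.

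\begin{theorem}\label{main thm}
Let $(\M_i^n,g_i,O_i)$ be a sequence of pointed closed Riemannian manifolds such that, for some $\Lambda<\infty$,
\be\label{hyp}
\int_{\M_i}|Ric^-|^2\,d\nu_{O_i}\le\Lambda^2 .
\ee
Then the following hold after passing to a subsequence.

(a) There are isometric embeddings of $(\M_i,\delta_i)$ into the Hilbert space $\ell^2$ under which the measures $\nu_{O_i}$ converge weakly to a probability measure $\nu_\infty$.

(b) There is a single integer $k\in\{0,1,\dots,n\}$ such that $\nu_\infty$ is $k$-rectifiable.

(c) If ${\rm Vol}(\M_i)\to0$, then $k\le n-1$.
\end{theorem}

Part (a) says that $(\M_i,\delta_i,\nu_{O_i})$ converges in the Gromov-Prokhorov sense. Assumption \eqref{hyp} is made at one base point only, and $\Lambda$ is arbitrary. Nothing is assumed about volume, diameter, or doubling, Sobolev or Poincar\'e constants. With $\oint$ denoting the average over the manifold, we obtain

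\begin{corollary}\label{cor}
Suppose that $\sup_i\oint_{\M_i}|Ric^-|^2<\infty$, and let $\e>0$. Then there are sets $\Omega_i\subset\M_i$ with ${\rm Vol}(\Omega_i)\ge(1-\e){\rm Vol}(\M_i)$ such that the conclusions of Theorem \ref{main thm} hold for any choice of $O_i\in\Omega_i$.

This applies to compact K\"ahler manifolds $(\M_i,\omega_i)$ of complex dimension $m\ge2$ and scalar curvature $R$, provided that $\oint R^2$ is bounded above and $c_1^2\cdot[\omega_i]^{m-2}/[\omega_i]^m$ is bounded below.
\end{corollary}

The last condition is automatic in a fixed K\"ahler class. If $c_1$ or $-c_1$ is nef, it holds for all K\"ahler classes, including collapsing ones.

For $n\ge4$ the assumption of Corollary \ref{cor} is much weaker than that of \cite{ZZ2}. In exchange, \eqref{mean LY} is not a pointwise bound, and the convergence is not Gromov-Hausdorff convergence of the Riemannian distances. We do not know whether the exponent $2$ can be lowered.

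The proofs in \cite{CC} and \cite{CN} rest on volume comparison and the splitting theorem, which are not available here. We work instead with the Fisher information tensor of the heat kernel. Its largest eigenvalue satisfies a Li-Yau type bound, with the sharp leading term $\frac1{2t}$ and an error controlled by \eqref{hyp}. So each direction that survives in the limit contributes at most $\frac12\ln\frac1t+O(1)$ to the entropy of the heat kernel. A commutator estimate shows that the number of such directions is constant. The entropy bound then gives a positive density, and a monotonicity formula turns this into rectifiability.

Several ingredients come from elsewhere. Embeddings by heat kernels go back to \cite{BBG}, and a different replacement for the Riemannian distance is used in \cite{LNN}. The entropy identities are those of \cite{Ni} and \cite{Bam}. The Fisher tensor is studied in \cite{Ge} for $Ric\ge0$, and in \cite{Bam}, \cite{CK} along the Ricci flow. The commutator formula is that of Ambrosio and Trevisan \cite{AT}, and the idea that Sobolev vector fields preserve dimension is due to Bru\`e and Semola \cite{BS}. Lemma \ref{lem chart} is Malliavin's integration by parts \cite{Ma}, and the last part of the proof follows Allard's approach to varifolds \cite{Al}.

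\section{Proof of the Li-Yau bound}

From now on we write $V=|Ric^-|$ and $P_t=e^{t\Delta}$. For a positive function $u$, set
\[
I(u)=\int_\M|\nabla\ln u|^2u\,dx,\quad D(u)=\int_\M|\nabla^2\ln u|^2u\,dx,\quad N(u)=\int_\M|\nabla\ln u|^4u\,dx .
\]

\begin{lemma}\label{lem single}
Let $u$ be as in Theorem \ref{thm LY}. Regard $I$, $D$, $N$ and $\kappa=(\int V^2u\,dx)^{1/2}$ as functions of the time $s$. Then
\be\label{IDN}
I^2\le nD,\qquad N\le(n+8)D,\qquad I(s)\le\frac ns+(n+8)\max V .
\ee
If $\omega$ is a positive $C^1$ function on $(0,\infty)$ with $\omega(s)=o(s)$ as $s\to0$, then for $0<t\le\infty$,
\be\label{weighted}
\int_0^t\omega D\,ds\le n\int_0^t\frac{\omega'^2}{\omega}\,ds+2(n+8)\int_0^t\omega\kappa^2\,ds .
\ee
\end{lemma}

\begin{proof}
Let $f=\ln u$. Integration by parts gives
\[
I=-\int u\,\Delta f,\qquad N=-\int u\,\big\langle\nabla^2f,\ |\nabla f|^2g+2\,df\otimes df\big\rangle .
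\]
The second tensor in the bracket has norm $\sqrt{n+8}\,|\nabla f|^2$, so the first two inequalities follow from the Cauchy-Schwarz inequality. By Bochner's formula,
\[
I'=-2D-2\int Ric(\nabla f,\nabla f)u\le-2D+2\kappa\sqrt N\le-D+(n+8)\kappa^2 .
\]
Since $D\ge I^2/n$, comparison with the Riccati equation gives the third inequality. Finally, $\omega'I\le\frac12\omega D+\frac{n\omega'^2}{2\omega}$, so
\[
(\omega I)'\le-\frac12\omega D+\frac{n\omega'^2}{2\omega}+(n+8)\omega\kappa^2 .
\]
As $\omega I\to0$ when $s\to0$, integration yields \eqref{weighted}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm LY}]
Let $Q=-\Delta f=|\nabla u|^2/u^2-\pa_tu/u$. Bochner's formula gives
\[
(\pa_t-\Delta)(uQ)=-2u\left(|\nabla^2f|^2+Ric(\nabla f,\nabla f)\right)\le-\frac2nuQ^2+2uV|\nabla f|^2 .
\]
Therefore
\[
(\pa_t-\Delta)\left[u\left(t^2Q-\frac{nt}2\right)\right]\le-\frac2nu\left(tQ-\frac n2\right)^2+2t^2uV|\nabla f|^2 .
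\]
Lemma \ref{lem single} with $\omega=s^2$ shows that
\be\label{s2N}
\int_0^ts^2N\,ds\le(n+8)\int_0^ts^2D\,ds\le4(n+8)^2\,t\,\big(1+t^2K(t)^2\big).
\ee
In particular $\int u\,(s^2Q)_+\le s^2\sqrt{nD}$ tends to zero along some sequence $s\to0$. By Kato's inequality for the positive part,
\[
\int u\left(t^2Q-\frac{nt}2\right)_+dx\le2\int_0^ts^2\kappa\sqrt N\,ds\le2t^{3/2}K(t)\left(\int_0^ts^2N\,ds\right)^{1/2}.
\]
Inserting \eqref{s2N} and dividing by $t^2$, we get \eqref{mean LY}.
\end{proof}

\section{Proof of the main theorem}

In the next five lemmas we fix $(\M,g,O)$ satisfying \eqref{hyp} and write $\nu=\nu_O$. The letter $C$ denotes constants depending only on $n$ and $\Lambda$. For smooth $v$, integration by parts in $\tau$ gives
\be\label{green}
\int\Delta v\,d\nu=\int v\,d\nu-v(O).
\ee
The density of $\nu$ is singular at $O$, so we also use the probability measure
\[
d\mu=\rho\,dx,\qquad\rho=\int_0^\infty\phi(\tau)p_\tau(O,\cdot)\,d\tau,\qquad\phi(\tau)=c_0e^{-\tau-1/\tau},
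\]
where $c_0$ is chosen so that $\int\phi=1$. The function $\rho$ is smooth and positive. For every $\e>0$ and every Borel function $0\le\psi\le1$ we have
\be\label{mu nu}
\int\psi\,d\mu\le c_0\int\psi\,d\nu,\qquad\int\psi\,d\nu\le\e+c_0^{-1}e^{1/\e}\int\psi\,d\mu .
\ee
We write $\|\cdot\|_q$ for the norm of $L^q(\mu)$, and
\[
\E_t\psi=\iint\psi(x,z)\,p_t(x,z)\,dz\,d\mu(x).
\]

\begin{lemma}\label{lem rho}
We have
\be\label{rho}
P_t\rho\le e^t\rho,\qquad\Delta\rho\le\rho,\qquad\|\nabla\ln\rho\|_4+\|\Delta\rho/\rho\|_2\le C .
\ee
If $v$ is a Lipschitz map from $\M$ to the unit ball of a Hilbert space, then
\be\label{increment}
\iint|(v\sqrt\rho)(x)-(v\sqrt\rho)(z)|^2p_t(x,z)\,dx\,dz+\E_t|v(x)-v(z)|^2\le Ct\,(1+\|\nabla v\|_2^2).
\ee
\end{lemma}

\begin{proof}
The first two inequalities hold because $e^\tau\phi$ is increasing and $\Delta\rho=-\int\phi'p_\tau(O,\cdot)\,d\tau$. This formula also gives $\|\Delta\rho/\rho\|_2^2\le\int\phi'^2/\phi$. By \eqref{weighted} with $\omega=\phi$,
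\be\label{phiD}
\int_0^\infty\phi(\tau)D(p_\tau(O,\cdot))\,d\tau\le C+C\int V^2d\mu\le C .
\ee
H\"older's inequality now gives $N(\rho)\le\int\phi\,N(p_\tau(O,\cdot))\,d\tau\le C$, which proves \eqref{rho}.

For any Lipschitz $h$, the spectral theorem yields $\iint|h(x)-h(z)|^2p_t\le2t\int|\nabla h|^2$. We apply this to $v\sqrt\rho$ and to $\sqrt\rho$. Then \eqref{increment} follows from
\[
\sqrt{\rho(x)}\,(v(x)-v(z))=(v\sqrt\rho)(x)-(v\sqrt\rho)(z)+v(z)\big(\sqrt{\rho(z)}-\sqrt{\rho(x)}\big).\qedhere
\]
\end{proof}

Let $l_t=\ln p_t$. The {\it Fisher tensor} of the heat kernel is
\[
\G_t(x)=\int d_xl_t\otimes d_xl_t\ p_t(x,z)\,dz .
\]
We denote its trace by $F_t$ and its largest eigenvalue by $\lambda_t$, and we set $w_t=(\lambda_t-\frac1{2t})_+$. Thus $F_t\le n(\frac1{2t}+w_t)$. We also put
\[
\mathcal D(t)=\E_t|\nabla_x^2l_t|^2,\qquad\mathcal N(t)=\E_t|\nabla_xl_t|^4,\qquad\mathcal N^*(t)=\int N(p_t(z,\cdot))\,d\mu(z).
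\]
The next lemma is a Li-Yau bound for one direction at a time.

\begin{lemma}\label{lem Fisher}
For $0<t\le1$,
\be\label{w}
\int w_t\,d\nu\le C,\qquad\int_0^ts^2\!\int w_s^2\,d\nu\,ds\le Ct^2,\qquad\int_1^\infty e^{-s}\!\int F_s\,d\nu\,ds\le C,
\ee
\be\label{DN}
\int_0^ts^2(\mathcal D+\mathcal N+\mathcal N^*)\,ds\le Ct,
\ee
\be\label{dyadic}
\int_0^t\left(\|w_s\|_2+\sqrt{s\,\mathcal N(s)}+\sqrt{s\,\mathcal N^*(s)}\right)ds\le C\sqrt t .
\ee
\end{lemma}

\begin{proof}
Bochner's formula for $d_xp_t\otimes d_xp_t/p_t$, integrated in $z$, reads
\be\label{eq G}
(\pa_t-\Delta)\G=-2\int(\nabla_x^2l_t)^2\,p_t\,dz-Ric\circ\G-\G\circ Ric .
\ee
Differentiating $\int p_t\,dz=1$ twice gives $\int\nabla^2_xl_t\ p_t\,dz=-\G$. Hence the integral in \eqref{eq G} is at least $\G^2$. Extend a unit eigenvector for $\lambda_t(x)$ by radial parallel transport. This shows that $(\pa_t-\Delta)\lambda\le-2\lambda^2+2V\lambda$ in the barrier sense. Where $\lambda=\frac1{2t}+w$, the inequality becomes
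\[
(\pa_t-\Delta)(t^2w)\le-2t^2w^2+2t^2Vw+tV .
\]
At the remaining points $0$ is a barrier for $w$. Consequently
\be\label{eq w}
(\pa_t-\Delta)(t^2w)\le-t^2w^2+t^2V^2+tV
\ee
holds everywhere in the barrier sense, and so in the sense of distributions.

Test \eqref{eq w} against $e^{-t}\rho_\e$, where $\rho_\e=\int_0^\infty e^{-\tau}p_{\tau+\e}(O,\cdot)\,d\tau$ is smooth and satisfies $\Delta\rho_\e\le\rho_\e$. There is no contribution from $t=0$, because $\int F_t\,dx=\int I(p_t(z,\cdot))\,dz=O(1/t)$ by \eqref{IDN}. Letting $\e\to0$, we get for all $t>0$
\[
e^{-t}t^2\int w_t\,d\nu+\int_0^te^{-s}s^2\!\int w_s^2\,d\nu\,ds\le\int_0^te^{-s}(s^2\Lambda^2+s\Lambda)\,ds .
\]
This implies \eqref{w}.

The trace of \eqref{eq G} and $\Delta\rho\le\rho$ give $\frac d{ds}\int F_s\,d\mu\le\int(1+2V)F_s\,d\mu-2\mathcal D$. Hence, by \eqref{w},
\[
2\int_0^ts^2\mathcal D\,ds\le\int_0^t\!\int(2s+s^2+2s^2V)F_s\,d\mu\,ds\le Ct .
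\]
Integrating by parts in $x$ as in Lemma \ref{lem single}, now with the weight $\rho(x)$, we find
\[
\mathcal N\le\sqrt{(n+8)\mathcal D\mathcal N}+\mathcal N^{3/4}\|\nabla\ln\rho\|_4 ,
\]
so that $\mathcal N\le C(\mathcal D+1)$. To bound $\mathcal N^*$, apply \eqref{s2N} to $p_s(z,\cdot)$, integrate against $d\mu(z)$, and use $\int P_s(V^2)\,d\mu\le e^s\int V^2d\mu$. This proves \eqref{DN}. Finally, the Cauchy-Schwarz inequality bounds the part of the integral in \eqref{dyadic} over $(t/2,t)$ by $C\sqrt t$, and we sum over dyadic intervals.
\end{proof}

Next we estimate the relative entropy
\[
H_t(x)=\int p_t(x,z)\ln\frac{p_t(x,z)}{\rho(z)}\,dz\ \ge0 .
\]

\begin{lemma}\label{lem entropy}
For every Lipschitz function $\chi:\M\to[0,1]$ and $0<t\le1$,
\be\label{entropy}
\int\chi H_t\,d\mu\le\int_t^1\!\int\chi F_s\,d\mu\,ds+C(1+\|\nabla\chi\|_2).
\ee
\end{lemma}

\begin{proof}
We first treat $t=1$. Since $(\pa_t-\Delta)H_t=-F_t$,
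\[
P_\tau H_1(O)=H_{\tau+1}(O)+\int_0^\tau P_rF_{\tau+1-r}(O)\,dr .
\]
Integrate against $\phi$, and use $\phi(\tau)\le e\,\phi(\tau+1)$ and $\phi\le c_0e^{-\tau}$. We obtain
\[
\int H_1\,d\mu\le e\int_0^\infty\phi(\tau)H_\tau(O)\,d\tau+c_0\int_1^\infty e^{1-s}\!\int F_s\,d\nu\,ds .
\]
The last term is bounded by \eqref{w}. For the other one, let
\[
\beta(z)=\int_0^\infty|\pa_\tau(\phi(\tau)p_\tau(O,z))|\,d\tau .
\]
Then $\phi(\tau)p_\tau(O,\cdot)\le\beta$ for every $\tau$. Also $\int\beta\,dz\le C$, by \eqref{phiD} and the inequality $\int|\Delta p_\tau|\,dz\le2\sqrt{nD(p_\tau)}$. By Jensen's inequality,
\[
\int_0^\infty\phi\,H_\tau(O)\,d\tau\le\int\rho\ln\frac\beta\rho\,dz+\int_0^\infty\phi\ln\frac1\phi\,d\tau\le\ln\int\beta\,dz+C\le C .
\]

For smaller times we use
\[
-\pa_sH_s(z)=I(p_s(z,\cdot))+P_s(\Delta\ln\rho)(z).
\]
The last term is bounded in $L^1(\mu)$ by \eqref{rho}. By the symmetry of the heat kernel,
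\[
\int\chi(z)I(p_s(z,\cdot))\,d\mu(z)-\int\chi F_s\,d\mu=\iint\big[(\chi\rho)(z)-(\chi\rho)(x)\big]\,|\nabla_xl_s|^2p_s\,dx\,dz .
\]
The bracket equals
\[
\big[(\chi\sqrt\rho)(z)-(\chi\sqrt\rho)(x)\big]\sqrt{\rho(z)}+(\chi\sqrt\rho)(x)\big[\sqrt{\rho(z)}-\sqrt{\rho(x)}\big].
\]
By \eqref{increment}, the double integral is therefore at most
\[
C(1+\|\nabla\chi\|_2)\big(\sqrt{s\,\mathcal N^*}+\sqrt{s\,\mathcal N}\big).
\]
Integration in $s$ and \eqref{dyadic} complete the proof.
\end{proof}

Define $\Psi:\M\to L^2((0,1)\times\M,\ t^2dt\,dz)$ by $\Psi(x)(t,z)=\sqrt{p_t(x,z)}$. Then $|\Psi|\le1$ and $|\Psi(x)-\Psi(y)|=\delta(x,y)$. On a fixed closed manifold one has $|\nabla_x^jl_t|\le C_{\M,j}(d(x,z)/t+t^{-1/2})^j$ for $t\le1$, see \cite{Hs}. With the Gaussian upper bound this gives $\int|\nabla^j_x\sqrt{p_t}|^2dz=O(t^{-j})$ uniformly in $x$, so $\Psi$ is of class $C^2$. Direct differentiation and \eqref{DN} show that
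\be\label{Psi}
d\Psi^*d\Psi=\frac14\int_0^1s^2\G_s\,ds,\qquad\|d\Psi\|_4+\|\nabla^2\Psi\|_2\le C .
\ee
In particular $\E_t\delta^2\le Ct$ by \eqref{increment}. Put
\be\label{def Y}
m_t(x)=\int e^{-\delta(x,z)^2/t}\,d\mu(z),\qquad Y_t(x,z)=\ln\frac{p_t(x,z)}{\rho(z)}+\frac{\delta(x,z)^2}t+\ln m_t(x).
\ee
Then $0<m_t\le1$ and $\int e^{-Y_t}p_t\,dz=1$ for every $x$. It follows that $\E_t(Y_t)_-\le1$ and $\int Y_t\,p_t\,dz\ge0$. The latter gives, for $0\le\chi\le1$,
\be\label{mass}
\int\chi\ln\frac1{m_t}\,d\mu\le\int\chi H_t\,d\mu+C .
\ee

\begin{lemma}\label{lem compact}
There are numbers $\e_J\to0$, depending only on $n$ and $\Lambda$, and a linear isometry of the closed span of $\Psi(\M)$ into $\ell^2$, with the following property. If $\pi_J$ is the projection to the first $J$ coordinates, then
\be\label{tail}
\|\Psi-\pi_J\Psi\|_2+\|d(\Psi-\pi_J\Psi)\|_2\le\e_J .
\ee
\end{lemma}

\begin{proof}
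By \eqref{mass}, \eqref{entropy} and \eqref{w}, we have $\int\ln(1/m_t)\,d\mu\le\frac n2\ln\frac1t+C$. Fix $\e>0$. Let $S$ be the set of points whose $\delta$-ball of radius $\e$ has $\mu$-measure at most $e^{-\e^2/t}$. On $S$ we have $m_t\le2e^{-\e^2/t}$. Hence $\mu(S)\le\e$ if $t=t(\e,n,\Lambda)$ is small enough. A maximal subset of $\M\setminus S$ with mutual distances greater than $2\e$ has at most $e^{\e^2/t}$ points. The mean square distance from $\Psi$ to the span of their images is at most $4\e^2+\e$.

We take as coordinate axes the eigenvectors of the trace class operator $\int\Psi\otimes\Psi\,d\mu$ with nonzero eigenvalues, in decreasing order. The first $J$ of them span a subspace that minimizes the mean square distance among subspaces of dimension $J$. Thus $v=\Psi-\pi_J\Psi$ tends to zero in $L^2(\mu)$ at a rate depending only on $n$ and $\Lambda$. The same holds for $dv$, since
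\[
\|dv\|_2^2=\frac12\int|v|^2\Delta\rho\,dx-\int\langle v,\Delta v\rangle\,d\mu\le C\|v\|_2 .\qedhere
\]
\end{proof}

From now on $\Psi=(\Psi^1,\Psi^2,\dots)$ takes values in $\ell^2$. A {\it chart} of size $j\ge1$ is a pair $\mathfrak c=(\mathcal I,\chi_0)$. Here $\mathcal I$ is a set of $j$ indices, and $0\le\chi_0\le1$ is a smooth function with compact support in the positive definite $j\times j$ matrices. These data do not depend on the manifold. We write $\pi_{\mathcal I}:\ell^2\to\R^j$ for the coordinate projection and set
\[
\Phi=\pi_{\mathcal I}\Psi,\qquad a=\big(\langle\nabla\Psi^\alpha,\nabla\Psi^{\beta}\rangle\big)_{\alpha,\beta\in\mathcal I},\qquad\chi=\chi_0(a).
\]
Constants $C_{\mathfrak c}$ may depend on the chart as well as on $n$ and $\Lambda$. By \eqref{Psi}, $\|\nabla\chi\|_2\le C_{\mathfrak c}$.

\begin{lemma}\label{lem chart}
For a chart of size $j$, any Borel set $E\subset\R^j$ and any $t,A>0$,
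\be\label{ac}
\int_{\Phi^{-1}(E)}\chi\,d\mu\le C_{\mathfrak c}|E|^{1/j},\qquad\int_{\{m_t>At^{j/2}\}}\chi\,d\mu\le C_{\mathfrak c}A^{-1/j}.
\ee
\end{lemma}

\begin{proof}
Let $X_\alpha=\sum_\beta(a^{-1})_{\alpha\beta}\nabla\Psi^\beta$ near the support of $\chi$. For $\psi\in C_c^\infty(\R^j)$ we have $X_\alpha(\psi\circ\Phi)=(\pa_\alpha\psi)\circ\Phi$. Hence, by \eqref{rho} and \eqref{Psi},
\[
\left|\int(\pa_\alpha\psi)(\Phi)\,\chi\,d\mu\right|=\left|\int\psi(\Phi)\dv(\chi\rho X_\alpha)\,dx\right|\le C_{\mathfrak c}\sup|\psi| .
\]
So $\Phi_*(\chi\mu)$ has a density whose total variation is at most $C_{\mathfrak c}$. By the Sobolev inequality in $\R^j$, this density is bounded in $L^{j/(j-1)}$, which gives the first estimate.

Next, $t^{-j/2}m_t\le h\circ\Phi$, where $h$ is the convolution of $\Phi_*\mu$ with $t^{-j/2}e^{-|\cdot|^2/t}$. Since $\int_{\R^j}h=\pi^{j/2}$, the second estimate follows from the first with $E=\{h>A\}$.
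\end{proof}

We can now prove the structure theorem.

\begin{proof}[Proof of Theorem \ref{main thm}]
We apply the constructions above to each $\M_i$ and usually omit the index $i$. The measures $\Psi_*\mu$ live on the unit ball of $\ell^2$, and by \eqref{tail} they form a tight family. By \eqref{mu nu}, so do the measures $\Psi_*\nu$. Along a subsequence they converge weakly to probability measures $\mu_\infty$ and $\nu_\infty$. This proves (a). The inequalities \eqref{mu nu} pass to the limit, so $\mu_\infty$ and $\nu_\infty$ have the same null sets. It is therefore enough to prove (b) for $\mu_\infty$.

Let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $d\Psi$. They satisfy $|\nabla\sigma_j|\le|\nabla^2\Psi|$. We may assume that the distribution of each $\sigma_j$ under $\mu$ converges weakly. Choose $\eta_i\to0$ so slowly that, for each $j$, $\mu(\sigma_j>\eta_i)$ converges to the mass that the limiting distribution gives to $(0,\infty)$. Then
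\be\label{gap}
\lim_{\eta\to0}\limsup_{i\to\infty}\mu(\eta_i<\sigma_j\le\eta)=0 .
\ee
Define
\[
k_i(x)=\#\{j:\ \sigma_j(x)>\eta_i\}.
\]
This is the number of directions at $x$ that survive in the limit. We record two of its properties.

First, compute $F_s$ in an orthonormal basis that diagonalizes $d\Psi^*d\Psi$. Each of the first $k_i$ directions contributes at most $\frac1{2s}+w_s$. By \eqref{Psi}, each of the others contributes at most $4\eta_i^2/t^2$ to $\int_t^1F_s\,ds$. Write $L=\frac12\ln\frac1t$. Then \eqref{entropy} and \eqref{w} give
\be\label{upper}
\int\chi H_t\,d\mu\le L\int\chi k_i\,d\mu+C(1+\|\nabla\chi\|_2)+4n\eta_i^2t^{-2}.
\ee

Second, for $1\le j\le n$ and $\e>0$ there is a finite family of charts of size $j$, independent of $i$, such that
\be\label{cover}
\limsup_{i\to\infty}\mu\big(k_i\ge j,\ \text{and }\chi<1\text{ for every chart of the family}\big)\le\e .
\ee
Indeed, by \eqref{gap}, \eqref{Psi} and \eqref{tail}, we can choose $\eta$ and then $J$ so that, for large $i$, the inequalities
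\[
\sigma_j\ge\eta,\qquad|d\Psi|\le1/\eta,\qquad|d(\Psi-\pi_J\Psi)|\le\eta/2
\]
hold on $\{k_i\ge j\}$ outside a set of measure $\e$. Where they hold, the $j$-th singular value of $d(\pi_J\Psi)$ is at least $\eta/2$. By the Cauchy-Binet formula, some $\mathcal I\subset\{1,\dots,J\}$ then has $\det a\ge(\eta/2)^{2j}/\binom Jj$, while $\tr a\le\eta^{-2}$. These matrices form a compact set, on which we let $\chi_0=1$.

The main point of the proof is the following

\begin{claim}
After passing to a subsequence, there is an integer $k$ with $\mu(k_i\ne k)\to0$.
\end{claim}

We prove the claim in three steps.

\step{step 1. The heat kernel detects $k_i$.}

Let $Z_t(x,z)=L^{-1}\ln(p_t(x,z)/\rho(z))$. We show that
\be\label{Z}
\lim_{t\to0}\limsup_{i\to\infty}\E_t|Z_t(x,z)-k_i(x)|=0 .
\ee
By \eqref{upper} with $\chi=1$, we have $\limsup_i\E_t(Z_t-k_i)\le C/L$. So it suffices to estimate $\E_t(k_i-Z_t)_+$. From \eqref{def Y}, $\E_t(Y_t)_-\le1$ and $\E_t\delta^2\le Ct$, we get
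\[
\E_t(k_i-Z_t)_+\le\frac CL+\int\left(k_i-\frac1L\ln\frac1{m_t}\right)_+d\mu .
\]
Assume $L>1$. The integrand is at most $n$, and it vanishes where $k_i=0$. Where $k_i=j\ge1$ and $m_t\le Lt^{j/2}$, it is at most $(\ln L)/L$. By \eqref{cover} and \eqref{ac},
\[
\limsup_{i\to\infty}\mu(k_i=j,\ m_t>Lt^{j/2})\le\e+C_\e L^{-1/j},
\]
with $C_\e$ independent of $t$. Letting $t\to0$ and then $\e\to0$ gives \eqref{Z}.

\step{step 2. A commutator estimate.}

Fix $1\le j\le n$ and let $U=\{k_i\ge j\}$. Suppose that $f=f_i$ are smooth functions with
\be\label{test}
\int\left(|\nabla f|^2+|\nabla^2f|^2+|\nabla\Delta f|^2\right)\rho^{-1}dx\le B^2,
\ee
where $B$ does not depend on $i$. We show that
\be\label{harmonic}
\lim_{i\to\infty}\int_U\Delta f\,dx=0 .
\ee

Let $X=\nabla f$, acting on functions by differentiation. The operator $XP_t-P_tX$ has the kernel
\[
\mathcal C_t(x,z)=\langle\nabla f(x),\nabla_xp_t\rangle+\dv_z\big(p_t\nabla f(z)\big),
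\]
and $\int\mathcal C_t(x,z)\,dz=0$. Moreover $XP_t-P_tX=\int_0^tP_s(X\Delta-\Delta X)P_{t-s}\,ds$, and Bochner's formula gives
\[
(X\Delta-\Delta X)v=-2\dv\big(\nabla^2f(\nabla v)\big)+\langle\nabla\Delta f,\nabla v\rangle .
\]
Note that the curvature has cancelled. It follows that
\begin{align*}
\mathcal C_t(x,z)=\int_0^t\!\int\Big[&2\nabla^2f\big(\nabla_yp_s(x,y),\nabla_yp_{t-s}(y,z)\big)\\
&+p_s(x,y)\langle\nabla\Delta f,\nabla_yp_{t-s}(y,z)\rangle\Big]dy\,ds .
\end{align*}
Let $0\le\psi(x,z)\le1$ be measurable, and put $\bar\psi_s(y)=\iint\psi(x,z)p_s(x,y)p_{t-s}(y,z)\,dx\,dz$. We apply the Cauchy-Schwarz inequality first in $(x,z)$ and then in $y$, to get
\[
\iint\psi|\mathcal C_t|\,dx\,dz\le2B\int_0^t\left(\int\bar\psi_sF_sF_{t-s}\,d\mu\right)^{1/2}ds+B\int_0^t\left(\int F_s\,d\mu\right)^{1/2}ds .
\]
By \eqref{w}, the last term is at most $CB\sqrt t$, and
\[
\left(\int\bar\psi_sF_sF_{t-s}\,d\mu\right)^{1/2}\le C\left[\frac{\|\bar\psi_s\|_1^{1/2}}{\sqrt{s(t-s)}}+\frac1{\sqrt s}+\frac1{\sqrt{t-s}}+\|w_s\|_2+\|w_{t-s}\|_2\right].
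\]
By \eqref{increment} with $v=1$,
\[
\|\bar\psi_s\|_1\le\E_t\psi+\iint|\rho(y)-\rho(x)|\,p_s(x,y)\,dx\,dy\le\E_t\psi+C\sqrt t .
\]
Using \eqref{dyadic}, we conclude that for $t\le1$
\be\label{commutator}
\iint\psi|\mathcal C_t|\,dx\,dz\le CB\left[(\E_t\psi)^{1/2}+t^{1/4}\right].
\ee

Choose a smooth function $\Theta$ with $\Theta=0$ on $(-\infty,j-1]$, $\Theta=1$ on $[j,\infty)$ and $0\le\Theta'\le2$. Then $\Theta(k_i)=1_U$. Put
\[
q_t(x)=\int\Theta(Z_t)\,p_t\,dz,\qquad\psi=|\Theta(Z_t)-1_U(x)|\le2|Z_t-k_i(x)| .
\]
Adding a divergence in $z$, which integrates to zero, we compute
\begin{align*}
-\int q_t\Delta f\,dx
&=\iint\Big[\big\langle\nabla f(x),\nabla_x(\Theta(Z_t)p_t)\big\rangle+\dv_z\big(\Theta(Z_t)p_t\nabla f(z)\big)\Big]dx\,dz\\
&=\iint\big(\Theta(Z_t)-1_U(x)\big)\,\mathcal C_t\,dx\,dz\\
&\quad+\frac1L\iint\Theta'(Z_t)\Big[\mathcal C_t-p_t\big(\Delta f+\langle\nabla f,\nabla\ln\rho\rangle\big)(z)\Big]dx\,dz .
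\end{align*}
Here the term $1_U(x)$ could be inserted because $\int\mathcal C_t\,dz=0$. The first integral is bounded by \eqref{commutator}. The last line is at most $CB/L$ in absolute value, by \eqref{rho}, \eqref{test} and the case $\psi=1$ of \eqref{commutator}. Also $|\int(q_t-1_U)\Delta f\,dx|\le CB(\E_t\psi)^{1/2}$. Altogether,
\[
\left|\int_U\Delta f\,dx\right|\le CB\left[(\E_t|Z_t-k_i|)^{1/2}+t^{1/4}+L^{-1}\right].
\]
Letting $i\to\infty$ and then $t\to0$, we obtain \eqref{harmonic} from \eqref{Z}.

\step{step 3. A zero-one law.}

For a fixed $\zeta\in C_c^\infty(0,1)$, let
\[
v_\zeta=\int\zeta(\tau)P_\tau1_U\,d\tau,\qquad f=\int\zeta(\tau)P_\tau\big(\rho\,{\rm sign}\,\Delta v_\zeta\big)\,d\tau .
\]
Then $\int_U\Delta f\,dx=\|\Delta v_\zeta\|_1$. To check \eqref{test}, write $P_\tau(\rho\,{\rm sign}\,\Delta v_\zeta)$ as the difference of the solutions with initial values $(2+{\rm sign}\,\Delta v_\zeta)\rho$ and $2\rho$. Each of these solutions $u$ is positive, has mass between $1$ and $3$, and satisfies $u\le3e\rho$ for $\tau\le1$. Thus $\int V^2u\,dx\le C$, and Lemma \ref{lem single} gives
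\[
\int_0^1\tau^2\int\frac{|\nabla u|^2+|\nabla^2u|^2}\rho\,dx\,d\tau\le C\int_0^1\tau^2(I+D+N)\,d\tau\le C .
\]
Since $\Delta\int\zeta u\,d\tau=-\int\zeta'u\,d\tau$, this proves \eqref{test}. Therefore $\|\Delta v_\zeta\|_1\to0$.

Now let $\zeta,\tilde\zeta\in C_c^\infty(0,1)$ be nonnegative with integral one. Their difference is the derivative of a function $\hat\zeta\in C_c^\infty(0,1)$, and $v_\zeta-v_{\tilde\zeta}=-\Delta v_{\hat\zeta}$. Hence $\|v_\zeta-v_{\tilde\zeta}\|_1\to0$. Take $\tilde\zeta$ supported in $(0,\tau_0)$ and $\eta<1$, and compare $1_U$ with the Lipschitz function $\min(\sigma_j/\eta,1)$. By \eqref{rho} and \eqref{increment},
\[
\|v_{\tilde\zeta}-1_U\|_1\le(1+e)\left[\eta_i/\eta+\mu(\eta_i<\sigma_j\le\eta)\right]+C\sqrt{\tau_0}/\eta .
\]
Let $i\to\infty$, $\tau_0\to0$ and $\eta\to0$, in this order. By \eqref{gap}, the function $v=v_\zeta$ satisfies $\|v-1_U\|_1\to0$. Since $0\le v(1-v)\le|v-1_U|$ and $2|\nabla v|^2=(1-2v)\Delta v-\Delta(v(1-v))$, it follows that
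\[
2\|\nabla v\|_2^2\le\|\Delta v\|_1+\|v(1-v)\|_2\,\|\Delta\rho/\rho\|_2\to0 .
\]

By \eqref{mu nu}, the functions $v-1_U$, $\Delta v$ and $|\nabla v|$ tend to zero in $\nu$-measure. The first two are uniformly bounded. The third is bounded in $L^4(\nu)$, by \eqref{w} and the inequality $|\nabla P_\tau1_U|^2\le\lambda_\tau$. So all three tend to zero in $L^2(\nu)$. Applying \eqref{green} to $(v-v(O))^2$, we find
\[
\int(v-v(O))^2d\nu=2\int\left[(v-v(O))\Delta v+|\nabla v|^2\right]d\nu\to0 .
\]
Hence the variance $\nu(U)(1-\nu(U))$ of $1_U$ tends to zero. This holds for each $j$, and $\mu\le c_0\nu$. The claim is proved.

\medskip

It remains to show that $\mu_\infty$ is $k$-rectifiable. Regard $m_t$ as the function $y\mapsto\int e^{-|y-y'|^2/t}d\Psi_*\mu(y')$ on the unit ball of $\ell^2$. For fixed $t$ these functions are equi-Lipschitz and bounded below, and they converge pointwise to the corresponding function for $\mu_\infty$. So we may pass to the limit in integrals of $\ln m_t$.

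If $k=0$, then \eqref{mass} and \eqref{upper} give $\int\ln(1/m_t)\,d\mu_\infty\le C$ for all $t\le1$. As $t\to0$, $m_t(y)$ decreases to $\mu_\infty(\{y\})$. Thus $\mu_\infty$ is purely atomic.

Suppose that $k\ge1$. Take the families in \eqref{cover} with $j=k$ and $\e=1,\frac12,\frac13,\dots$. Along a diagonal subsequence, $\Psi_*(\chi\mu)$ converges to a measure $\mu_\chi\le\mu_\infty$ for each of these countably many charts. By \eqref{cover} and the claim, a set that is null for every $\mu_\chi$ is null for $\mu_\infty$. We therefore fix one chart and prove that $\mu_\chi$ is $k$-rectifiable.

\step{step 4. Positive upper density.}

Let $B_r(y)$ denote balls in $\ell^2$, and let $\Gamma_t(y)=t^{-k/2}e^{-|y|^2/t}$. By \eqref{ac}, $(\pi_{\mathcal I})_*\mu_\chi$ is absolutely continuous on $\R^k$. In particular $\mu_\chi\ll\mathcal H^k$. For any finite Borel measure $\gamma$ on $\ell^2$, the Hardy-Littlewood maximal theorem for $(\pi_{\mathcal I})_*\gamma$ shows that
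\be\label{growth}
\sup_{r>0}r^{-k}\gamma(B_r(y))<\infty\quad\text{for $\mu_\chi$-a.e. }y .
\ee

By \eqref{mass}, \eqref{upper} and the claim, for each $t\le1$,
\[
\limsup_{i\to\infty}\int\chi\ln\frac{t^{k/2}}{m_t}\,d\mu\le C_{\mathfrak c}.
\]
By the second estimate in \eqref{ac}, the negative part of the integrand also has integral at most $C_{\mathfrak c}$. Hence
\[
\int|\ln(\Gamma_t*\mu_\infty)|\,d\mu_\chi\le C_{\mathfrak c}\qquad\text{for all }t\le1 .
\]
Fatou's lemma gives $\limsup_{t\to0}\Gamma_t*\mu_\infty>0$ at $\mu_\chi$-a.e. point.

We may replace $\mu_\infty$ by $\mu_\chi$ in this statement. To see this, let $S=\{d\mu_\chi/d\mu_\infty\ge\e\}$, and let $\gamma$ be the restriction of $\mu_\infty$ to the complement of $S$. Since $\gamma(S)=0$, the density theorem \cite[2.10.19]{Fe}, which holds in any metric space, gives $\gamma(B_r(y))=o(r^k)$ for $\mathcal H^k$-a.e. $y\in S$. At such points $\Gamma_t*\gamma\to0$. As $\mu_\infty\le\e^{-1}\mu_\chi+\gamma$ and $\e$ is arbitrary, we obtain
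\be\label{positive}
\limsup_{t\to0}\Gamma_t*\mu_\chi(y)>0\quad\text{for $\mu_\chi$-a.e. }y .
\ee

\step{step 5. A monotonicity formula.}

Near the support of $\chi$ in $\M_i$, define $T:\R^k\to\ell^2$ by $Te_\alpha=d\Psi(\nabla\Psi^\alpha)$, $\alpha\in\mathcal I$. Then $\pi_{\mathcal I}T=a$, so $b=T^*T\ge a^2$. Thus $b^{-1}$ and $Tb^{-1}$ are bounded by $C_{\mathfrak c}$ on the support of $\chi$. The operator $\Pi=Tb^{-1}T^*$ is an orthogonal projection of rank $k$, and we write $\Pi^\perp=1-\Pi$.

For a $C^1$ map $\xi:\ell^2\to\ell^2$, integrate the divergence of the vector field $\chi\rho\sum_\alpha\langle Tb^{-1}e_\alpha,\xi(\Psi)\rangle\nabla\Psi^\alpha$. The result is
\be\label{variation}
\int\tr\big(\Pi\,D\xi(\Psi)\big)\chi\,d\mu=-\int\langle{\bf h},\xi(\Psi)\rangle\,d\mu,
\ee
where
\[
{\bf h}=\rho^{-1}\sum_\alpha\dv\big(\chi\rho\nabla\Psi^\alpha\otimes Tb^{-1}e_\alpha\big).
\]
Since $|\nabla(Tb^{-1})|\le C_{\mathfrak c}|\nabla T|$, we have
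\[
|{\bf h}|\le C_{\mathfrak c}\left[|\nabla^2\Psi|(1+|d\Psi|)+|\nabla\ln\rho|\right],\qquad\text{so}\qquad\|{\bf h}\|_{4/3}\le C_{\mathfrak c}.
\]
Hence the measures $\Psi_*(|{\bf h}|\mu)$ are tight. By \eqref{Psi} and \eqref{tail}, so are the measures $(\Psi,T)_*(\chi\mu)$ on $\ell^2\times(\ell^2)^k$. Let $\gamma_0$ and $W$ be their limits along a subsequence. The first marginal of $W$ is $\mu_\chi$. All the measures $(\Psi,T)_*(\chi\mu)$ live on the closed set $\{\pi_{\mathcal I}T\in\supp\chi_0\}$, where $\Pi$ is a continuous function of $T$.

Fix $y_0$, write $\bar y=y-y_0$, and take $\xi(y)=\Gamma_t(\bar y)\bar y$. Then
\[
\tr(\Pi\,D\xi)=-2t\,\pa_t\Gamma_t(\bar y)+\frac2t|\Pi^\perp\bar y|^2\Gamma_t(\bar y).
\]
Passing to the limit in \eqref{variation}, we get
\[
\left|\pa_t(\Gamma_t*\mu_\chi)(y_0)-\frac1{t^2}\int|\Pi^\perp\bar y|^2\Gamma_t(\bar y)\,dW\right|\le\frac1{2t}\int|\bar y|\,\Gamma_t(\bar y)\,d\gamma_0 .
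\]
By \eqref{growth}, the right side is $O(t^{-1/2})$ for $\mu_\chi$-a.e. $y_0$. This has two consequences at such points.

First, $\lim_{t\to0}\Gamma_t*\mu_\chi(y_0)$ exists, and it is positive by \eqref{positive}. By \eqref{growth} for $\mu_\chi$, the contribution from outside $B_{A\sqrt t}(y_0)$ tends to zero as $A\to\infty$, uniformly in $t$. Therefore
\be\label{lower}
\liminf_{r\to0}r^{-k}\mu_\chi(B_r(y_0))>0 .
\ee
Second, the term containing $\Pi^\perp$ is integrable over $0<t<1$. Since $\int_0^1t^{-2}\Gamma_t(\bar y)\,dt\ge c|\bar y|^{-k-2}$ for $|\bar y|\le1$, we get
\be\label{excess}
\mathcal E(y_0):=\int_{0<|\bar y|\le1}\frac{|\Pi^\perp\bar y|^2}{|\bar y|^{k+2}}\,dW(y,T)<\infty .
\ee

\step{step 6. Bi-Lipschitz pieces.}

For an integer $A\ge1$, let $E$ be the Borel set of points $y$ such that $\mathcal E(y)\le A$ and $\mu_\chi(B_r(y))\ge r^k/A$ for all $r\le1$. By \eqref{lower} and \eqref{excess}, these sets cover $\mu_\chi$-almost everything. Integrate \eqref{excess} over $y_0\in E$ and use Fubini's theorem. We find that for $\mu_\chi$-a.e. $y$ there is an orthogonal projection $\Pi$ of rank $k$ with
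\[
\int_{E\cap B_1(y)}\frac{|\Pi^\perp(y_0-y)|^2}{|y_0-y|^{k+2}}\,d\mu_\chi(y_0)<\infty .
\]
By the density theorem, $\mu_\chi(B_r(y)\setminus E)=o(r^k)$ for $\mu_\chi$-a.e. $y\in E$. At a point $y\in E$ with both properties,
\be\label{cone}
\mu_\chi\left(\left\{y_0\in B_{2r}(y):\ |\Pi^\perp(y_0-y)|\ge\tfrac15|y_0-y|\right\}\right)=o(r^k).
\ee
Suppose that $y'\in E$, $r=|y'-y|$ and $|\Pi^\perp(y'-y)|\ge r/2$. Then $B_{r/4}(y')$ lies in the set in \eqref{cone} and has measure at least $(r/4)^k/A$. This is impossible for small $r>0$. Thus $|\Pi(y'-y)|\ge\frac12|y'-y|$ for all $y'\in E$ close to $y$.

Let $\{\Pi_l\}$ be a countable dense set of orthogonal projections of rank $k$. For integers $l,m$, let $E_{l,m}$ be the set of $y\in E$ such that
\[
|\Pi_l(y'-y)|\ge\tfrac14|y'-y|\qquad\text{for all }y'\in E\text{ with }|y'-y|<1/m .
\]
These sets are closed in $E$, and we have just shown that they cover almost all of $E$. Divide $E_{l,m}$ into countably many Borel pieces of diameter less than $1/m$. On each piece $\Pi_l$ is a bi-Lipschitz map into a $k$-plane. Together with $\mu_\chi\ll\mathcal H^k$, this proves (b).

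Finally, suppose that $k=n$. By \eqref{cover}, some chart of size $n$ has $\int\chi\,d\mu\ge c>0$ along a subsequence. By \eqref{ac}, the Lebesgue measure of $\Phi(\supp\chi)\subset\R^n$ is bounded below by a positive constant. By the area formula it is at most $C_{\mathfrak c}{\rm Vol}(\M_i)$. So the volumes do not tend to zero, which proves (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By the symmetry of the heat kernel, the average of $\int V^2d\nu_O$ over $O\in\M_i$ equals $\oint V^2$. So we can take
\[
\Omega_i=\left\{O:\ \int V^2d\nu_O\le\e^{-1}\oint_{\M_i}V^2\right\}
\]
and use Chebyshev's inequality. In the K\"ahler case, integrating the square of the Ricci form against $\omega^{m-2}$ gives the classical identity
\[
\oint|Ric|^2=\frac12\oint R^2-8\pi^2m(m-1)\frac{c_1^2\cdot[\omega]^{m-2}}{[\omega]^m}.
\]
The assumptions bound the right side from above.
\end{proof}

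\begin{remark}\label{rmk}
The following example explains the choice of distance. Fix a small closed ball $B$ in a flat torus $T^n$, $n\ge5$. Attach finitely many handles of radius and length $r$, with ends in $B$, placed so that any two points of $B$ become at most $\e$ apart. Each handle contributes $O(r^{n-4})$ to $\int|Ric|^2$. If $r\to0$ fast enough as $\e\to0$, then $\oint|Ric|^2\to0$ and the heat kernels converge to that of the torus (cf. \cite{CF}). In the Riemannian distance, however, the manifolds converge to $T^n/B$, and the limit measure has both an atom and an $n$-dimensional part. So Theorem \ref{main thm} (b) does not hold for the Riemannian distance.
\end{remark}

\end{document}
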